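\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\CB}{\mathrm{CB}}
\newcommand{\uy}{\underline{y}}
\DeclareMathOperator{\ann}{ann}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumptions}[theorem]{Assumptions}
\newtheorem{discussion}[theorem]{Assumptions and Discussion}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Faithful components of the canonical module]
{Faithful Components of the Canonical Module, \\ and the Geometry of Cayley--Bacharach Sets}
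\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 14N05; Secondary 13D40, 13H10, 14E05}

\begin{abstract}
We prove the conjecture of Levinson and Ullery: a set of at most $(c+1)r+1$ points satisfying the Cayley--Bacharach condition in degree $r$ lies on a union of positive-dimensional linear spaces whose dimensions add up to at most $c$. We also show that a Cayley--Bacharach set of fewer than $m(r-m+3)$ points lies on a curve of degree less than $m$, which was known in the plane and for $m\le 5$. Both bounds are sharp and hold in every characteristic. They come from the submodule generated by one graded component of the canonical module, the first from its direct summands and the second from its annihilator.
\end{abstract}

\maketitle

\section{Introduction}

The question behind this paper is how much of the geometry of a finite set of points can be read from a single graded component of its canonical module. A nonempty finite set $X\subset\PP^n$ satisfies the \emph{Cayley--Bacharach condition} $\CB(r)$ if every form of degree $r$ that vanishes at all but one of its points vanishes at the remaining point too. Complete intersections are the classical examples. General fibers of rational maps to projective space are another source, and through them the condition has become a basic tool for bounding degrees of irrationality \cite{BCD, BDELU, SU}. One expects a small set satisfying $\CB(r)$ to be in very special position. For instance, such a set has at least $r+2$ points, and it lies on a line if it has at most $2r+1$ \cite{BCD}.

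This fact has been extended in two directions, and each has led to an open problem. In the first, the line is replaced by a \emph{plane configuration}, that is, a union of linear subspaces of positive dimension. The sum of their dimensions is called the dimension of the configuration. Levinson and Ullery \cite{LU} conjectured that, for $X$ satisfying $\CB(r)$,
\begin{equation}\label{LUconj}
|X|\le (c+1)r+1 \ \Longrightarrow \ X \text{ lies on a plane configuration of dimension} \le c .
\end{equation}
They proved this for $r\le 2$, for $c\le 3$, and for $(c,r)=(4,3)$. Linh and Long \cite{LL} added the case $c=4$. In the second direction, the line is replaced by a possibly reducible curve, and one asks whether
\begin{equation}\label{Pconj}
|X|< m(r-m+3) \ \Longrightarrow \ X \text{ lies on a curve of degree} <m .
\end{equation}
For points in $\PP^2$ this is a result of Lopez and Pirola \cite{LP}, closely related to a theorem of Ellia and Peskine \cite{EP}. In $\PP^n$, following work of Stapleton and Ullery \cite{SU}, Picoco \cite{P} proved it for $m\le 5$ and left larger $m$ as a question. Banerjee \cite{B} obtained results of this type when $r$ is large compared with the degree of the curve, and Wang \cite[Lemma 5.6]{W} has a version with large numerical constants. Our goal is to prove (\ref{LUconj}) and (\ref{Pconj}) for all values of the parameters and in every characteristic.

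We work in the setting of Fouli, Polini and Ulrich \cite{FPU}. For a standard graded Cohen--Macaulay algebra $R$ with canonical module $\omega$, they study the submodules $[\omega]_tR$ generated by one graded component, and they show that the annihilators of these modules control colon ideals and cores. If $R$ is the homogeneous coordinate ring of $X$, then $\CB(r)$ says precisely that $[\omega]_{-r}R$ is faithful (compare \cite{GKR} and \cite[Section 5]{FPU}). We put two questions to this module: which equations are forced to annihilate it, and how does it split?

The first question makes sense in any dimension $d\geq 1$. Suppose that the $h$-vector of $R$ satisfies $h_j=h_{j+1}=\delta$ with $1\le\delta\le j$. We show that $[\omega]_{t}R$ is then annihilated, for every $t\le d-j$, by an unmixed ideal of the ambient polynomial ring of dimension $d+1$ and multiplicity $\delta$ (see Theorem~\ref{ann}). The ideal itself comes from the work of Bigatti, Geramita and Migliore on maximal growth \cite{BGM}, which also underlies Wang's lemma. On the other hand, if a component of low degree is faithful and the multiplicity of $R$ is small, then such an index $j$ must exist, and faithfulness turns the annihilating equations into equations of $R$ (see Corollary~\ref{lift}).

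As for the second question, the direct summands of $[\omega]_{-r}R$ define a canonical partition $X=X_1\sqcup\dots\sqcup X_\ell$, and faithfulness passes to the parts (see Proposition~\ref{blocks}). On each part we can apply the linear version of Kneser's addition theorem due to Mirandola and Z\'emor \cite{MZ}. The resulting estimate for a single part is also a special case of the splitting theorem of Lovitz and Petrov \cite{LoP}. For minimally dependent sets, where $[\omega]_{-r}$ is one-dimensional, sharp bounds were found by Li and Liu \cite{LiLiu}. What we add is that the partition applies to every Cayley--Bacharach set and that the linear spans $\langle X_i\rangle$ form the configuration predicted by the conjecture. In fact
\[
|X|\ \ge\ r\sum_{i=1}^{\ell}\dim\langle X_i\rangle+2\ell ,
\]
which is stronger than (\ref{LUconj}) (see Theorem~\ref{LU}).

The statement (\ref{Pconj}) follows from our results on annihilators (see Theorem~\ref{curve}). We go on to show that the curve of least degree through $X$ is unique, that its genus is constrained by $|X|$, and that the Cayley--Bacharach condition is an instance of the residue theorem on this curve (see Theorem~\ref{structure}). We also obtain a version for non-reduced schemes (see Corollary~\ref{schemes}). As applications we find gaps in the possible sizes of minimally dependent sets, and gaps in the possible degrees of rational maps from a smooth hypersurface to projective space (see Corollaries~\ref{circuits} and \ref{gaps}).

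\section{What does a faithful component force?}

In this section we work with rings of arbitrary positive dimension.

\begin{assumptions}\label{setup}
Let $k$ be an algebraically closed field, $S=k[x_0,\dots,x_n]$ a standard graded polynomial ring, and $\m$ its homogeneous maximal ideal. Let $R=S/I$ be a graded Cohen--Macaulay quotient of dimension $d\ge1$, with graded canonical module $\omega$. Fix linear forms $\uy=y_1,\dots,y_d$ in $S$ that form a system of parameters of $R$, and set $h_i=\dim_k[R/(\uy)R]_i$. The multiplicity of $R$ is $e(R)=\sum_i h_i$. For an integer $r\ge0$ we write
\[
M_r=[\omega]_{d-1-r}R .
\]
\end{assumptions}

If $h(z)=\sum h_iz^i$, then the Hilbert series of $\omega$ is $z^dh(z^{-1})/(1-z)^d$. Hence $M_r\ne0$ if and only if $h_0,\dots,h_{r+1}$ are all positive.

We need special cases of two classical theorems on the Hilbert function $H$ of a graded quotient of a polynomial ring. By Macaulay's theorem \cite[4.2.10]{BH}, if $H(i)\le i$ then $H(i+1)\le H(i)$, so that $H$ is non-increasing from degree $i$ on. In particular,
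\begin{equation}\label{mac}
h_i\ge\min\{i+1,h_l\}\qquad\text{for }0\le i\le l .
\end{equation}
By Gotzmann's persistence theorem \cite[4.3.3]{BH}, if the defining ideal is generated in degrees at most $j$ and $H(j)=H(j+1)\le j$, then $H$ is constant from degree $j$ on.

A faithful component imposes inequalities on the $h_i$. The argument is the one Stanley gave for domains \cite{St}; for points see \cite{GKR}.

\begin{lemma}\label{sums}
In the setting of \ref{setup}, suppose that $R$ is generically Gorenstein and $M_r$ is faithful. Then
\[
(h_0+\dots+h_i)+(h_0+\dots+h_{r-i})\le e(R)\qquad\text{for }0\le i\le r .
\]
\end{lemma}

\begin{proof}
Put $t=d-1-r$ and let $\p$ be a minimal prime of $R$. Then $\omega_\p\cong R_\p$, and every proper submodule of this module is killed by the socle of $R_\p$. Therefore $(M_r)_\p=\omega_\p$, and the elements of $[\omega]_t$ that fail to generate $\omega_\p$ form a proper subspace. As $k$ is infinite, some $w\in[\omega]_t$ generates $\omega$ at every minimal prime. Since $R$ has no embedded primes, multiplication by $w$ gives an exact sequence
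\[
0\longrightarrow R(-t)\longrightarrow\omega\longrightarrow Q\longrightarrow0 ,
\]
in which $Q$ is zero or Cohen--Macaulay of dimension $d-1$. The numerator of the Hilbert series of $Q$, namely $(z^dh(z^{-1})-z^th(z))/(1-z)$, thus has non-negative coefficients. The coefficient of $z^{t+i}$ is $\sum_{l>r-i}h_l-\sum_{l\le i}h_l$.
\end{proof}

Our main technical result produces elements in the annihilator of a graded component. For points, the ideal $L$ and the regularity bound in the proof go back to \cite[Section 3]{BGM}. We give the whole argument, since we need it without restrictions on the characteristic or on $R$.

\begin{theorem}\label{ann}
In the setting of \ref{setup}, suppose that $h_j=h_{j+1}=\delta$ with $1\le\delta\le j$. Let $I'$ be the ideal generated by the forms in $I$ of degree at most $j$, and let $L$ be the intersection of the primary components of $I'$ of maximal dimension. Then
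\begin{itemize}
\item[(a)] $S/L$ has dimension $d+1$ and multiplicity $\delta$;
\item[(b)] $LR\subset\ann_R([\omega]_tR)$ for every $t\le d-j$.
\end{itemize}
\end{theorem}

\begin{proof}
Set $A=S/I'$, and let a bar denote reduction modulo $(\uy)$. The surjection $\overline A\to\overline R$ is bijective in degrees at most $j$. Hence the Hilbert function of $\overline A$ equals $\delta$ in degree $j$ and is at least $\delta$ in degree $j+1$. By the theorems of Macaulay and Gotzmann it equals $\delta$ in all degrees $\ge j$. So $\overline A$ has dimension one and multiplicity $\delta$.

The ring $\overline A/H^0_\m(\overline A)$ is Cohen--Macaulay of dimension one and multiplicity $\delta$. Its Hilbert function increases strictly until it reaches $\delta$. Thus in degrees $\ge\delta-1$ this function equals $\delta$ and $H^1_\m(\overline A)$ vanishes. Comparing the two Hilbert functions, we see that $H^0_\m(\overline A)$ vanishes in degrees $\ge j$. It follows that
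\[
\reg\overline A\le j-1 .
\]

We claim that $\uy$ is a regular sequence on $A$. Let $F_\bullet$ be the minimal graded free $S$-resolution of $A$. The Koszul homology $H_1(\uy;A)=\Tor_1^S(A,\overline S)$ is a quotient of the kernel of $\overline{F_1}\to\overline S$. This kernel is generated in degrees $\le j+1$, because $F_1$ is generated in degrees $\le j$ and $\Tor_2^{\overline S}(\overline A,k)$ is concentrated in degrees $\le j+1$. On the other hand $H_1(\uy;R)=0$, so $H_1(\uy;A)$ is a quotient of $H_1(\uy;I/I')$. The latter is concentrated in degrees $\ge j+2$, since $I/I'$ is concentrated in degrees $\ge j+1$. Therefore $H_1(\uy;A)=0$, as claimed.

Consequently $A$ has dimension $d+1$ and multiplicity $\delta$, which proves (a). Moreover $\reg A\le j-1$, and so
\begin{equation}\label{van}
[H^d_\m(A)]_u=0\qquad\text{for }u\ge j-d .
\end{equation}

The ideal $N=L/I'$ of $A$ has dimension at most $d$ as a module, and it maps onto $LR$. Hence $H^d_\m(N)\to H^d_\m(LR)$ is surjective. The composition
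\[
H^d_\m(N)\longrightarrow H^d_\m(LR)\longrightarrow H^d_\m(R)
\]
factors through $H^d_\m(A)$. By (\ref{van}), the map $H^d_\m(LR)\to H^d_\m(R)$ is therefore zero in degrees $\ge j-d$. By local duality, the restriction map
\[
\omega=\Hom_R(R,\omega)\longrightarrow\Hom_R(LR,\omega)
\]
is zero in degrees $\le d-j$. This is (b).
\end{proof}

In the next corollary faithfulness is used twice, first to verify the hypothesis of Theorem~\ref{ann} and then to exploit its conclusion.

\begin{corollary}\label{lift}
In the setting of \ref{setup}, suppose that $R$ is generically Gorenstein, that $M_r$ is faithful, and that $e(R)<m(r-m+3)$ for a positive integer $m$. Then $I$ contains an unmixed homogeneous ideal $L$ such that $S/L$ has dimension $d+1$ and its multiplicity $\delta$ satisfies
\[
\delta<m,\qquad 2\delta\le r+1,\qquad \delta(r-\delta+3)\le e(R).
\]
\end{corollary}

\begin{proof}
Replacing $m$ by the positive integer $r+3-m$ if the latter is smaller, we may assume that $2m\le r+3$. Set $p=\lfloor r/2\rfloor$ and $q=\lceil r/2\rceil$, so that $p\ge m-2$ and $q\ge m-1$.

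Suppose that $h_q\ge m$. Then (\ref{mac}) gives $h_0+\dots+h_i\ge m(i+1)-\binom m2$ for $0\le i\le q$. Lemma~\ref{sums} with $i=p$ yields
\[
e(R)\ge m(r+2)-m(m-1)=m(r-m+3),
\]
contrary to our hypothesis. Thus $h_q\le m-1\le q$. By Macaulay's theorem, and because $M_r\ne0$,
\[
m-1\ge h_q\ge h_{q+1}\ge\dots\ge h_{r+1}\ge1 .
\]
The list $h_q,\dots,h_{r+1}$ has $p+2\ge m$ terms, so two consecutive terms coincide. Let $j$ be the largest index with $q\le j\le r$ and $h_j=h_{j+1}$, and call the common value $\delta$. Then $1\le\delta\le m-1\le j$, and $2\delta\le r+1$.

Let $L$ be the ideal of Theorem~\ref{ann}. Since $d-1-r\le d-j$, it annihilates $M_r$. As $M_r$ is faithful, $L\subset I$.

Finally, $h_i\ge\min\{i+1,\delta\}$ for $0\le i\le j$ by (\ref{mac}). The maximality of $j$ shows that $h_{j+1}>\dots>h_{r+1}\geq 1$, so $h_i\ge r+2-i$ for $j<i\le r+1$. Therefore
\[
e(R)\ge\sum_{i=0}^{r+1}\min\{i+1,\,\delta,\,r+2-i\}\ge\delta(r+2)-2\binom\delta2=\delta(r-\delta+3). \qedhere
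\]
\end{proof}

\section{Direct summands of a component}

We now specialize to reduced points, where the modules $M_r$ can be written down in terms of functions.

\begin{discussion}\label{points}
Let $X\subset\PP^n_k$ be a nonempty finite set, and take $R=S/I_X$ in \ref{setup}. Thus $d=1$, $e(R)=|X|$ and $M_r=[\omega]_{-r}R$. We write $H_X$ for the Hilbert function of $R$ and $\langle X\rangle$ for the linear span of $X$.

Normalize the coordinates of the points of $X$ by $y_1=1$. For $i\geq 0$, evaluation identifies $R_i$ with a subspace of the algebra $k^X$ of functions on $X$. It contains $1$, and $R_iR_l=R_{i+l}$. Here the product of two subspaces means the span of the products of their elements. Since $[H^1_\m(R)]_i=k^X/R_i$, local duality gives
\[
[\omega]_{-i}=R_i^{\perp}=\Big\{w\in k^X \ \Big|\ \sum_{P\in X}w(P)f(P)=0\ \text{ for all } f\in R_i\Big\},
\]
and $R$ acts on $\omega$ by multiplication of functions. For a subset $Y\subset X$ we write $\omega_Y$ for the canonical module of its coordinate ring. Then $[\omega_Y]_{-i}$ consists of the elements of $[\omega]_{-i}$ that vanish outside $Y$.

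Every $k$-subalgebra of $k^X$ consists of the functions that are constant on the parts of some partition of $X$. In particular, there are only finitely many subalgebras.
\end{discussion}

The following dictionary is well known; see \cite{GKR}.

\begin{lemma}\label{dict}
In the setting of \ref{points}, the following are equivalent:
\begin{itemize}
\item[(a)] $X$ satisfies $\CB(r)$;
\item[(b)] $M_r$ is faithful;
\item[(c)] some $w\in[\omega]_{-r}$ vanishes at no point of $X$.
\end{itemize}
If they hold and $f$ is a form of degree $l\le r$, then $\{P\in X\mid f(P)\ne0\}$ is empty or satisfies $\CB(r-l)$.
\end{lemma}

\begin{proof}
The characteristic function of a point $P$ lies in $R_r$ if and only if all elements of $R_r^\perp$ vanish at $P$. So (a) says that the supports of the elements of $[\omega]_{-r}$ cover $X$. This is equivalent to (b), because a form annihilates $w$ exactly when it vanishes on the support of $w$. It is equivalent to (c) because $k$ is infinite. For the last assertion take $w$ as in (c) and consider $fw\in[\omega]_{l-r}$.
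\end{proof}

To split $M_r$ we use the subalgebra
\[
E_r=\{\lambda\in k^X\mid\lambda[\omega]_{-r}\subset[\omega]_{-r}\}=\{\lambda\in k^X\mid\lambda R_r\subset R_r\}.
\]
The two descriptions agree because multiplication by $\lambda$ is self-adjoint for the pairing in \ref{points}. We call the parts of the partition corresponding to $E_r$ the \emph{$r$-blocks} of $X$.

\begin{proposition}\label{blocks}
In the setting of \ref{points}, let $X_1,\dots,X_\ell$ be the $r$-blocks of $X$.
\begin{itemize}
\item[(a)] $M_r=\bigoplus_{i=1}^\ell[\omega_{X_i}]_{-r}R$.
\item[(b)] Each set $X_i$ has only one $r$-block.
\item[(c)] If $X$ satisfies $\CB(r)$, then so does each $X_i$.
\end{itemize}
\end{proposition}

\begin{proof}
The characteristic function $\varepsilon_i$ of $X_i$ belongs to $E_r$, so $\varepsilon_i[\omega]_{-r}=[\omega_{X_i}]_{-r}$. The $\varepsilon_i$ are orthogonal idempotents with sum $1$, which gives (a). If a function on $X_i$ preserves $[\omega_{X_i}]_{-r}$, then by (a) its extension by zero lies in $E_r$. Hence it is constant on $X_i$, proving (b). For (c), take $w$ as in Lemma~\ref{dict}(c). Then $\varepsilon_iw\in[\omega_{X_i}]_{-r}$ vanishes at no point of $X_i$.
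\end{proof}

Our estimate for a single block rests on a linear analogue of Kneser's theorem, due to Mirandola and Z\'emor \cite{MZ}. We recall the proof of the case we need. Its method goes back to Hou, Leung and Xiang \cite{HLX}.

\begin{lemma}\label{kneser}
Let $U$ and $V$ be subspaces of $k^X$ containing $1$. If the constants are the only functions $\lambda$ with $\lambda UV\subset UV$, then $\dim UV\ge\dim U+\dim V-1$.
\end{lemma}

\begin{proof}
We first show, for any two subspaces $U,V$ containing $1$, that there are a subalgebra $B$ and a $B$-submodule $N$ of $k^X$ with
\begin{equation}\label{dyson}
V\subset N\subset UV\qquad\text{and}\qquad\dim B+\dim N\ge\dim U+\dim V .
\end{equation}
We use induction on $\dim U$. If $UV\subset V$, take $B=k[U]$ and $N=V$. Otherwise, as $V$ is spanned by units of $k^X$, there is a unit $v\in V$ with $vU\not\subset V$. The spaces $U'=U\cap v^{-1}V$ and $V'=V+vU$ contain $1$. They satisfy $U'V'\subset UV$, $\dim U'+\dim V'=\dim U+\dim V$, and $\dim U'<\dim U$. The induction hypothesis for $U',V'$ gives (\ref{dyson}).

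Now let $u\in U$ be a unit. Apply (\ref{dyson}) to $u^{-1}U$ and $V$, and multiply by $u$. We obtain a subalgebra $B_u$ and a $B_u$-module $N_u$ with $uV\subset N_u\subset UV$ and $\dim B_u+\dim N_u\ge\dim U+\dim V$. The units are Zariski dense in $U$, and there are finitely many subalgebras. Hence for some subalgebra $B$ the units $u$ with $B_u=B$ span $U$. The corresponding modules $N_u$ add up to $UV$, which is therefore a $B$-module. Our hypothesis forces $B=k$, and the inequality follows.
\end{proof}

Combining the last two results we bound the spans of all blocks at once.

\begin{theorem}\label{spans}
In the setting of \ref{points}, let $X_1,\dots,X_\ell$ be the $r$-blocks of $X$. Then
\[
|X|\ \ge\ r\sum_{i=1}^\ell\dim\langle X_i\rangle+\ell+\dim_k[\omega]_{-r} .
\]
\end{theorem}

\begin{proof}
By Proposition~\ref{blocks}(a) and (b) we may assume that $\ell=1$, that is, $E_r=k$. Let $1\le t\le r$. If $\lambda R_t\subset R_t$, then multiplying by $R_{r-t}$ shows that $\lambda\in E_r=k$. So Lemma~\ref{kneser} applies to $R_t=R_1R_{t-1}$ and gives
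\[
H_X(t)\ge H_X(t-1)+H_X(1)-1=H_X(t-1)+\dim\langle X\rangle .
\]
Hence $H_X(r)\ge r\dim\langle X\rangle+1$. It remains to note that $|X|=H_X(r)+\dim_k[\omega]_{-r}$.
\end{proof}

\section{Cayley--Bacharach sets}

We can now prove the two statements from the introduction. We start with the conjecture of Levinson and Ullery.

\begin{theorem}\label{LU}
In the setting of \ref{points}, suppose that $X$ satisfies $\CB(r)$ with $r\ge1$, and let $X_1,\dots,X_\ell$ be its $r$-blocks. Then every $\langle X_i\rangle$ has positive dimension, and
\[
|X|\ \ge\ r\sum_{i=1}^\ell\dim\langle X_i\rangle+2\ell .
\]
In particular, if $|X|\le(c+1)r+1$, then $X$ lies on a plane configuration of dimension at most $c$.
\end{theorem}

\begin{proof}
Each $X_i$ satisfies $\CB(r)$ by Proposition~\ref{blocks}(c). Hence it is not a single point, and $[\omega_{X_i}]_{-r}\ne0$. Thus $\dim_k[\omega]_{-r}\ge\ell$, and Theorem~\ref{spans} gives the inequality. If $|X|\le(c+1)r+1$, we conclude that $r\sum_i\dim\langle X_i\rangle<(c+1)r$. So $\bigcup_i\langle X_i\rangle$ is a plane configuration of dimension at most $c$.
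\end{proof}

\begin{remark}
Theorem~\ref{LU} holds for sets of rational points over an arbitrary field. Indeed, extending the field affects neither the condition $\CB(r)$ nor the dimensions of the spans of subsets.
\end{remark}

Next we prove (\ref{Pconj}). By a \emph{curve} we mean a reduced closed subscheme of $\PP^n_k$ of pure dimension one. It may be reducible or disconnected.

\begin{theorem}\label{curve}
In the setting of \ref{points}, suppose that $X$ satisfies $\CB(r)$ and that $|X|<m(r-m+3)$ for a positive integer $m$. Then the least degree $\delta$ of a curve containing $X$ satisfies
\[
\delta<m,\qquad 2\delta\le r+1,\qquad\delta(r-\delta+3)\le|X| .
\]
\end{theorem}

\begin{proof}
The ring $R$ is reduced, and $M_r$ is faithful by Lemma~\ref{dict}. Let $L\subset I_X$ be the ideal of Corollary~\ref{lift}. Its radical defines a curve containing $X$, so $\delta\le e(S/L)$. The three inequalities hold for $e(S/L)$. They pass to $\delta$ because $x(r-x+3)$ is increasing for $x\le(r+3)/2$.
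\end{proof}

Applying this theorem to subsets of $X$ gives much more information about the curve. We use two facts about a curve $C$ of degree $\delta$.

First, $C$ is cut out set-theoretically by forms of degree $\delta$, as one sees from the cones over its general projections to a plane.

Second, the ideal sheaf $\cI_C$ is $\delta$-regular. For integral curves this follows from \cite[Theorem 1.1]{GLP}. The general case follows by induction on the number of components, since $\reg(K\cap K')\le\reg K+\reg K'$ for homogeneous ideals with $\dim S/(K+K')\le1$ \cite{C}. In particular,
\begin{equation}\label{regC}
H^1(\cI_C(i))=H^2(\cI_C(i))=0\quad\text{and}\quad H_C(i)=\delta i+\chi(\cO_C)\qquad\text{for }i\ge\delta-1,
\end{equation}
where $H_C$ is the Hilbert function of $S/I_C$.

\begin{theorem}\label{structure}
Under the hypotheses of Theorem~\ref{curve}, let $C$ be a curve of least degree $\delta$ containing $X$.
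\begin{itemize}
\item[(a)] The ideals $I_C$ and $I_X$ agree in degrees at most $r-\delta+2$. In particular, $C$ is the zero set of $[I_X]_\delta$, and is therefore unique.
\item[(b)] $|X|\ge r\delta+2\chi(\cO_C)$.
\item[(c)] $[\omega]_{-r}\cong\Hom_{\cO_C}(\cI_X/\cI_C,\,\omega_C(-r))$, where $\omega_C$ is the dualizing sheaf of $C$.
\end{itemize}
\end{theorem}

\begin{proof}
Let $D$ be an irreducible component of $C$, of degree $\epsilon$, and let $C'$ be the union of the other components. By the minimality of $\delta$, the subset $Y=X\setminus C'$ of $D$ is nonempty and lies on no curve of degree less than $\epsilon$. Choose a form of degree $\delta-\epsilon$ that vanishes on $C'$ and at no point of $Y$. Lemma~\ref{dict} shows that $Y$ satisfies $\CB(r-\delta+\epsilon)$. Theorem~\ref{curve}, applied to $Y$ with $m=\epsilon$, now forces
\[
|Y|\ge\epsilon(r-\delta+3).
\]
By B\'ezout's theorem, every form of degree at most $r-\delta+2$ that vanishes on $X$ vanishes on $D$. This proves the first assertion of (a). The second follows because $\delta\le r-\delta+2$.

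Both $\delta-1$ and $r-\delta+1$ lie between $\delta-1$ and $r-\delta+2$. Hence Lemma~\ref{sums}, part (a) and (\ref{regC}) give
\[
|X|\ge H_C(\delta-1)+H_C(r-\delta+1)=r\delta+2\chi(\cO_C),
\]
which is (b).

Finally, $[\omega]_{-r}$ is dual to $H^1(\cI_X(r))$. By (\ref{regC}) this group is isomorphic to $H^1(C,(\cI_X/\cI_C)(r))$, and Serre duality on $C$ yields (c).
\end{proof}

When $X$ avoids the singular points of $C$, the space in (c) is $H^0(C,\omega_C(X)(-r))$. Thus all the relations responsible for $\CB(r)$ come from twisted differentials on $C$ with simple poles along $X$.

Call $X$ \emph{minimally dependent} in degree $r$ if it fails to impose independent conditions on forms of degree $r$, while all its proper subsets do. The sizes of such sets have gaps.

\begin{corollary}\label{circuits}
If $X$ is minimally dependent in degree $r$, then there is no positive integer $m$ with $(m-1)r+2<|X|<m(r-m+3)$.
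\end{corollary}

\begin{proof}
The space $[\omega]_{-r}$ is spanned by one function, which vanishes nowhere on $X$. So $X$ satisfies $\CB(r)$ and $E_r=k$. Suppose that $|X|<m(r-m+3)$, and let $C$ and $\delta\le m-1$ be as in Theorem~\ref{structure}.

By (\ref{regC}) the map $S_r\to H^0(\cO_C(r))$ is surjective. Hence the characteristic function of any connected component of $C$ restricts to an element of $E_r$. Every component of $C$ meets $X$, so $C$ is connected and $\chi(\cO_C)\le1$. Therefore
\[
|X|=H_X(r)+1\le H_C(r)+1\le\delta r+2\le(m-1)r+2 . \qedhere
\]
\end{proof}

By factoring out an annihilator we can dispense with both reducedness and the Cayley--Bacharach condition. For $n=2$ the next result is contained in the work of Ellia and Peskine \cite{EP}.

\begin{corollary}\label{schemes}
Let $Z\subset\PP^n_k$ be a zero-dimensional scheme that fails to impose independent conditions on forms of degree $r\geq 0$. If $\deg Z<m(r-m+3)$ for a positive integer $m$, then there is a locally Cohen--Macaulay subscheme $C\subset\PP^n_k$ of pure dimension one and degree $\delta<m$ such that $2\delta\le r+1$ and
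\[
\deg(Z\cap C)\ge\delta(r-\delta+3).
\]
\end{corollary}

\begin{proof}
Let $R=S/I_Z$. By hypothesis there is a nonzero $w\in[\omega]_{-r}$. Multiplication by $w$ embeds $R'=R/\ann_R(w)$ in $\omega$, so $R'$ is Cohen--Macaulay of dimension one. Its canonical module $\omega'=0:_\omega\ann_R(w)$ contains $w$. Hence $[\omega']_{-r}R'$ is a faithful $R'$-module.

At each minimal prime of $R'$, the modules $R'$ and $\omega'$ have the same length, so the embedding $R'\to\omega'$ is bijective there. Thus $R'$ is generically Gorenstein. As $e(R')\le\deg Z$, Corollary~\ref{lift} applies to $R'$. The resulting ideal $L$ defines a scheme $C$ as required, because $Z\cap C$ contains $\operatorname{Proj}R'$.
\end{proof}

The standard examples show that neither (\ref{LUconj}) nor (\ref{Pconj}) can be improved.

\begin{example}
(a) As in \cite{LU}, let $X$ consist of $(c+1)r+2$ points on a rational normal curve in $\PP^{c+1}_k$, where $r\ge2$. A form of degree $r$ that vanishes at all but one of them vanishes on the curve, so $X$ satisfies $\CB(r)$. A linear space of dimension $a$ with $1\le a\le c$ contains at most $a+1\le2a$ points of $X$. Hence a plane configuration of dimension at most $c$ contains at most $2c<|X|$ of them.

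(b) Suppose that $2m\le r+3$, and let $X\subset\PP^2_k\subset\PP^n_k$ be a reduced complete intersection of plane curves of degrees $m$ and $r-m+3$. It satisfies $\CB(r)$ by the Cayley--Bacharach theorem, and it lies on no plane curve of degree less than $m$. Projecting generically onto the plane, we see that it lies on no curve of degree less than $m$ in $\PP^n_k$ either.
\end{example}

\section{Fibers of rational maps}

We close by returning to the situation that motivated both problems. In this section $k=\mathbb C$.

\begin{proposition}\label{fibers}
Let $W\subset\PP^n$ be a smooth irreducible projective variety of dimension $s\geq 1$ with $H^0(W,\omega_W(-r))\ne0$ for some $r\ge1$. Let $\varphi\colon W\dashrightarrow\PP^s$ be a dominant rational map of degree $\gamma$. Then a general fiber of $\varphi$ lies on a plane configuration of dimension at most $(\gamma-2)/r$. If $\gamma<m(r-m+3)$ for a positive integer $m$, it also lies on a curve of degree $\delta<m$ with $2\delta\le r+1$.
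\end{proposition}

\begin{proof}
A general fiber $X$ satisfies $\CB(r)$, by the following standard argument (see \cite{BCD, BDELU}). Fix a nonzero section $\eta$ of $\omega_W(-r)$. For every form $f$ of degree $r$, the trace of $f\eta$ is a holomorphic $s$-form on $\PP^s$, hence zero. Evaluating at a general point of $\PP^s$ gives a relation $\sum_{P\in X}w(P)f(P)=0$, where $w$ does not depend on $f$. No $w(P)$ is zero, because $X$ avoids the zeros of $\eta$. Now apply Lemma~\ref{dict} and Theorems~\ref{LU} and \ref{curve}.
\end{proof}

For smooth plane curves the next statement describes the known gaps among the degrees of base-point-free pencils \cite{GR}. It turns out to hold in every dimension.

\begin{corollary}\label{gaps}
Let $W\subset\PP^{s+1}$ be a smooth hypersurface of degree $D\ge s+3$, where $s\geq 1$, and let $m$ be a positive integer. There is no dominant rational map $W\dashrightarrow\PP^s$ whose degree $\gamma$ satisfies
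\[
(m-1)D<\gamma<m(D-s+1-m).
\]
\end{corollary}

\begin{proof}
Set $r=D-s-2$, so that $\omega_W=\cO_W(r)$, and suppose that a map of degree $\gamma<m(r-m+3)$ exists. By \cite[Theorem A]{BDELU}, $W$ is not covered by irreducible curves of gonality less than $D-s=r+2$. The gonality of a curve is at most its degree. Hence the curves in $W$ of degree at most $(r+1)/2$ lie in a proper closed subset, which a general fiber $X$ avoids.

Let $C$ be a curve of least degree containing $X$. Each of its components meets $X$, and Proposition~\ref{fibers} gives $\deg C\le\min\{m-1,(r+1)/2\}$. So no component of $C$ lies in $W$. B\'ezout's theorem yields $\gamma=|X|\le(m-1)D$.
\end{proof}

\end{document}
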